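\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,fullpage,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbf Z}
\newcommand{\Q}{\mathbf Q}
\newcommand{\F}{\mathbf F}
\newcommand{\C}{\mathbf C}
\newcommand{\PP}{\mathbf P}
\newcommand{\cM}{\mathcal M}
\newcommand{\cU}{\mathcal U}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\nss}{n_{\mathrm{ss}}}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Leb}{Leb}

\title{Slopes of symmetric powers of elliptic surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We determine the limiting distribution, as $k\to\infty$, of the slopes of the $k$-th symmetric power $L$-function of a general elliptic curve of given height over $\F_q(t)$, in any characteristic $p\ge5$. It is an explicit mixture of Gouv\^ea's distribution and Lebesgue measure. The corresponding lower bound for Newton polygons holds for every semistable curve with tame $j$-invariant, over any base curve.
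\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction and statement of the results}

Fix a prime $p\geq 5$ and let $q$ be a power of $p$. The Hecke polynomial at $p$ of a space of cuspforms is a symmetric power $L$-function of one special elliptic curve over a function field, the universal one. This article asks how the slopes are distributed when the universal curve is replaced by an arbitrary one. We answer the question for the general elliptic curve of each height over $\F_q(t)$.

\subsection{Gouv\^ea's distribution}
Gouv\^ea \cite{Gou} conjectured, on numerical evidence, that the $T_p$-slopes of cuspforms of fixed level, divided by the weight, become uniformly distributed on $[0,\frac1{p+1}]$. Taking both roots of each Hecke polynomial, the predicted limit is
\[
\mu_G:=\text{the uniform probability measure on }[0,\tfrac1{p+1}]\cup[\tfrac p{p+1},1].
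\]
Bergdall and Pollack showed that the slopes of their ghost series obey this law \cite{BP}. Liu, Truong, Xiao and Zhao \cite{LTXZ} proved the ghost conjecture, and with it the law, for $p\ge 11$ and residual representations which are reducible and very generic at $p$. See \cite{Wang,BP2} for later work.

All of this concerns modular curves. Wan's quadratic lower bound for Newton polygons \cite{Wan} comes from Dwork theory, which applies to other families as well, but it does not determine a distribution.

\subsection{Symmetric power $L$-functions}
Let $C/\F_q$ be a smooth, projective, geometrically connected curve of genus $g$. Let $E$ be a non-isotrivial semistable elliptic curve over $\F_q(C)$, with locus of good reduction $C^\circ$. Write $n_\infty$ and $\nss$ for the numbers of geometric points of $C$ with singular and with supersingular fiber. If $\alpha_x,\beta_x$ are the Frobenius eigenvalues at a closed point $x$ and $k\ge1$, then
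\[
L_k(E,T):=\prod_{x\in C^\circ}\prod_{i=0}^k\bigl(1-\alpha_x^{k-i}\beta_x^iT^{\deg x}\bigr)^{-1}
\]
is a polynomial of degree $(k+1)(2g-2+n_\infty)$. Its \emph{slopes} are the numbers $v_p(\gamma)/v_p(q)$, for $\gamma$ a reciprocal root. Restoring the Euler factors at the bad places removes $n_\infty$ slopes equal to $0$. The remaining slopes are symmetric under $s\mapsto k+1-s$.

\subsection{The distribution for a general curve}
For $d\ge1$, let $\cM_d$ be the variety over $\F_p$ of pairs $(a_4,a_6)$ of binary forms of degrees $4d$ and $6d$ with $4a_4^3+27a_6^2$ squarefree. We view its points as elliptic curves $y^2=x^3+a_4x+a_6$ over $\PP^1$. The associated surfaces are rational for $d=1$ and K3 for $d=2$. Our main result is the following.

\begin{theorem}[Section \ref{sec:generic}]\label{thm:main}
Let $p\geq5$ and $d\ge1$. For each $k\ge1$ there is a dense open subset $\cU_k\subset\cM_d$ such that $L_k(E,T)$ has the same slopes $s_1(k)\le s_2(k)\le\dotsb$ for all $q$ and all $E\in\cU_k(\F_q)$. As $k\to\infty$, the numbers $s_i(k)/k$ become equidistributed with respect to
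\[
\frac{d}{6d-1}\,\mu_G+\frac{5d-1}{6d-1}\,\Leb_{[0,1]}.
\]
\end{theorem}

For each $k$, then, the $s_i(k)$ are the slopes for a proportion $1-O(1/q)$ of the curves of height $d$ over $\F_q(t)$. Gouv\^ea's gap is filled in, but the density still jumps at $\frac1{p+1}$ and $\frac p{p+1}$. No regularity hypothesis is placed on $p$.

\subsection{A bound for every curve}
Say that $E$ is \emph{tame} if all ramification indices of $j:C\to\PP^1$ are prime to $p$. Set
\[
\chi:=2g-2+n_\infty+\nss,
\]
which is minus the Euler characteristic of the good ordinary locus, and
\[
\mu_E:=\chi\cdot\Leb_{[0,1]}-\frac{p+1}{p-1}\,\nss\cdot\Leb_{[\frac1{p+1},\frac p{p+1}]}.
\]
We work with Legendre transforms of Newton polygons. Put
\[
\Phi_k(E,s):=\sum_{\text{slopes }s'\text{ of }L_k(E,T)}\max(s-s',0),\qquad
\Psi_E(\lambda):=\int\max(\lambda-x,0)\,d\mu_E(x).
\]
An upper bound for $\Phi_k$ is the same thing as a lower bound for the Newton polygon.

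\begin{theorem}[Section \ref{sec:bound}]\label{thm:bound}
If $E$ is tame, then for all $k\geq1$ and $0\le\lambda\le1$,
\[
\Phi_k(E,\lambda k)\le k^2\Psi_E(\lambda)+O(\chi k),
\]
with an absolute implied constant.
\end{theorem}

This is stronger than the Hodge bound, whose limiting measure has atoms at $0$ and $1$. Theorem \ref{thm:main} says that it is asymptotically sharp for the general curve. We prove sharpness by degenerating the general curve to $d$ copies of an elliptic modular surface. For this we need Gouv\^ea's law on a full space of modular forms, whatever residual representations occur in it, and so we include a proof of the following input.

\begin{theorem}[Section \ref{sec:modular}]\label{thm:modular}
Let $N\ge5$ be prime to $p$ and let $E_N$ be the universal curve over $X_1(N)_{\F_p}$. As $k\to\infty$, the slopes of $L_k(E_N,T)$, divided by $k$, become equidistributed with respect to $\mu_G$.
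\end{theorem}

Several tools are borrowed. Bounding Newton polygons by the gain in overconvergence is the method of Dwork and Wan \cite{Wan}. The description of cohomology by forms and residues is Coleman's \cite{Col}. Explicit matrices of binomial type were used for $p=2$ by Buzzard and Calegari \cite{BC}. Playing a Hodge bound against the known determinant of $U_p$ on classical forms is an idea we take from \cite{LWX}.

\subsection{Individual curves}
We do \emph{not} prove that the slopes of a fixed non-modular curve over a fixed finite field become equidistributed, since the set $\cU_k$ depends on $k$. It is natural to ask whether $\Phi_k(E,\lambda k)/k^2\to\Psi_E(\lambda)$ for every tame $E$. Our argument in the modular case uses a basis of Hecke eigenforms (Lemma \ref{lem:basis}), and we know no substitute for it on a general curve. Our results are also only asymptotic, so they give no ghost-type formula for individual slopes.

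\subsection{Organization}
Section \ref{sec:bound} sets up overconvergent forms on $C$ and proves Theorem \ref{thm:bound}. Section \ref{sec:modular} treats modular curves, using an estimate deferred to Appendix \ref{app}. Section \ref{sec:generic} contains the degeneration argument and needs only the statements of the earlier theorems.

\subsection{Conventions}
We normalize $v_p(p)=1$ and $|x|=p^{-v_p(x)}$. The Hodge bundle is $\omega$, its degree is $\delta$, and $A=E_{p-1}$ is the usual lift of the Hasse invariant. The weight attached to $\Sym^k$ is $w=k+2$. Constants implied by $O$, $\ll$ and $\asymp$ never depend on $k$.

\section{A lower bound for Newton polygons}\label{sec:bound}

In this section $E$ is tame and we prove Theorem \ref{thm:bound}. We work over $\bar\F_p$ and $W=W(\bar\F_p)$.

Let $e_z$ be the ramification index at $z$ of the classifying map from $C$ to the compactified moduli stack of elliptic curves. It is prime to $p$. Let $Z$ consist of the supersingular points and the ordinary points of $C^\circ$ with $e_z>1$. The Kodaira--Spencer isomorphism and the Hasse invariant give
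\[
2g-2+n_\infty=2\delta+\sum_{z\in Z}(e_z-1),\qquad \sum_{z\text{ supersingular}}e_z=(p-1)\delta.
\]
Therefore
\begin{equation}\label{eq:chi}
\chi=(p+1)\delta+\sum_{z\in Z\text{ ordinary}}(e_z-1).
\end{equation}
In particular $\mu_E$ is a positive measure and $0<\#Z\le\chi$.

\subsection{Overconvergent forms}
For $z\in Z$, let $W[[x]]$ be the deformation ring of the fiber $E_z$. If $z$ is ordinary, we take $1+x$ to be the Serre--Tate parameter and put $r_z=\frac1{p-1}$. If $z$ is supersingular, we take $x$ to be the coordinate of Gross and Hopkins \cite{GH} and put $r_z=\frac1{p+1}$.

Deformations of a generically \'etale map of curves are unobstructed and local at the ramification points. So $C$ and its classifying map lift to $W$ in such a way that the map is $x=\xi^{e_z}$ at each $z\in Z$, for a local coordinate $\xi$, and has the same shape in the Tate parameter at each cusp. We write $C$ also for the generic fiber of this lift.

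For a tuple $v=(v_z)$ of non-negative rational numbers, let $C(v)$ be the affinoid obtained by deleting the discs $v_p(x)>v_z$ in the residue classes of $Z$. We always have $v_z<1$ at supersingular points, so $|A|=|x|$ on what remains of those residue classes. Elsewhere $|A|=1$. Let $M(v)=H^0(C(v),\omega^w)$, with the norm
\[
|f|^*:=|f|\cdot|A|^{-w/(p-1)},\qquad \|f\|_v:=\sup_{C(v)}|f|^*.
\]
Since $(|f|^*)^{p-1}$ is the absolute value of the function $f^{p-1}/A^w$, the maximum principle applies to $|f|^*$. We recall three standard facts.

\smallskip
\emph{Frobenius.} Dividing by the canonical subgroup gives a semilinear lift $\varphi$ of Frobenius on the ordinary locus of the moduli stack. On $0<v_p(x)<r_z$ it satisfies $|\varphi^*x/x^p-1|<1$. For supersingular $z$ see \cite[Theorem 3.10.7]{Katz}; for ordinary $z$ we have $\varphi^*x=(1+x)^p-1$. The classifying map is log \'etale away from $Z$, so $\varphi$ lifts uniquely to an overconvergent Frobenius on $C(0)$. Near $z$ the lift is
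\[
\varphi^*\xi=\xi^p(\varphi^*x/x^p)^{1/e_z}.
\]
It therefore extends to a finite flat map $C(v)\to C(pv)$ of degree $p$ whenever $v_z<r_z$ for all $z$.

The dual of the canonical isogeny induces $V^*:\omega\to\varphi^*\omega$, which multiplies norms by $|A|$. As $|\varphi^*A|=|A|^p$, its $w$-th power preserves $|\cdot|^*$. Hence $U=\frac1p\operatorname{Tr}_\varphi\circ V^*$ satisfies
\begin{equation}\label{eq:U}
\|Uf\|_{pv}\le p\,\|f\|_v\qquad(v_z<r_z).
\end{equation}

\smallskip
\emph{Periods.} On the disc $v_p(x)>r_z$ of the deformation space there are a coordinate $\pi$ with $|\pi|=|x|$, a generator $\eta$ of $\omega$ with $|\eta|=1$, and a horizontal basis $\mathbf a,\mathbf b$ of $H^1_{\rm dR}$, such that
\[
\eta=\mathbf a+\pi\mathbf b.
\]
For ordinary $z$, take $\pi=\log(1+x)$. For supersingular $z$, take the Gross--Hopkins period map, which restricts to an isomorphism of this disc \cite[\S25]{GH}. Then $\pi^{1/e_z}$ is a coordinate on the corresponding disc in $C$. On an annulus inside that disc, a form can be written
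\begin{equation}\label{eq:expansion}
f=\sum_{m\in e_z^{-1}\Z}a_{z,m}\pi^m\eta^w.
\end{equation}
Kodaira--Spencer sends $\eta^2$ to a constant multiple of $d\pi$, and so it sends $\eta^w$ to a constant multiple of $(\mathbf a+\pi\mathbf b)^kd\pi$. Thus $f$, viewed as a differential with values in $\Sym^kH^1_{\rm dR}$, has residue zero at $z$ if and only if
\begin{equation}\label{eq:residue}
a_{z,-1}=a_{z,-2}=\dots=a_{z,-k-1}=0.
\end{equation}

\smallskip
\emph{Cohomology.} Suppose that all $v_z>0$. Sending a form to its class gives a continuous map
\[
M(v)\to H^1_{\rm rig}(C^\circ\setminus Z,\Sym^k)
\]
which carries $U$ to $p^{k+1}F^{-1}$, where $F$ is Frobenius (compare \cite[\S5]{Col}). This map is onto. Indeed, the target is the algebraic de Rham cohomology, with log poles at the cusps, of the affine curve obtained by deleting the points $\xi=0$. There Kodaira--Spencer is an isomorphism, so every class is represented by an algebraic section of $\omega^w$.

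The kernel of the residue maps at $Z$ is the $F$-stable subspace $H=H^1_{\rm rig}(C^\circ,\Sym^k)$. By Poincar\'e duality and the trace formula, the slopes of $p^{k+1}F^{-1}$ on $H$ are the slopes of $L_k(E,T)$.

\subsection{The estimate}
Set $\epsilon=1/(2k+4)$, $r_z^\pm=(1\pm\epsilon)r_z$ and $R=pr^-$. Then $r_z^+<R_z$. Let $M'\subset M(R)$ be the subspace on which \eqref{eq:residue} holds for all $z$. It is closed and $U$-stable, and it surjects onto $H$.

Put $\nu(z,m)=\frac w{p-1}-m$ for supersingular $z$, and $\nu(z,m)=-m$ for ordinary $z$. On the circle $v_p(x)=v$, we have $|\pi^m\eta^w|^*=p^{\nu(z,m)v}$. For $0\le h\le k+2$ define
\[
M'_h:=\Bigl\{f\in M' : a_{z,m}=0\text{ whenever }0\le\nu(z,m)\le\frac h{(p-1)r_z}\Bigr\}.
\]

\begin{lemma}\label{lem:codim}
The codimension of $M'_h$ in $M'$ is at most $k\,\mu_E([0,h/k])+O(\chi)$.
\end{lemma}
\begin{proof}
We count the conditions not already implied by \eqref{eq:residue}. An ordinary $z$ contributes $(e_z-1)h+O(1)$. At a supersingular $z$, the indices in \eqref{eq:residue} have $\nu=\frac w{p-1}+i$ with $1\le i\le k+1$. The corresponding numbers $(p-1)r_z\nu$ run from $\frac k{p+1}+O(1)$ to $\frac{pk}{p+1}+O(1)$ in steps of $\frac{p-1}{p+1}$. So $z$ contributes
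\[
\frac{p+1}{p-1}\Bigl(e_zh-\Leb\bigl([0,h]\cap[\tfrac k{p+1},\tfrac{pk}{p+1}]\bigr)\Bigr)+O(1).
\]
Now sum over $z$ and use \eqref{eq:chi}.
\end{proof}

\begin{lemma}\label{lem:small}
If $f\in M'_h$, then $\|Uf\|_R\le p^{2-h}\|f\|_R$.
\end{lemma}
\begin{proof}
Let $f\ne0$. The norm $\|f\|_{r^+}$ is attained on the boundary circle at some $z$. Let $\ell(v)$ be $\log_p$ of the supremum of $|f|^*$ on the circle $v_p(x)=v$ at $z$. This is a convex function on $(0,R_z]$, and $\ell(v)\le\ell(r_z^+)$ for $v\le r_z^+$. Its right derivative at $r_z^+$ is therefore non-negative.

By \eqref{eq:expansion}, that derivative equals $\nu(z,m)$ for some $m$ with $a_{z,m}\ne0$. Since $f\in M_h'$, it exceeds $h/((p-1)r_z)$. Convexity gives
\[
\ell(R_z)-\ell(r_z^+)\ge h\Bigl(1-\frac{p+1}{p-1}\epsilon\Bigr)\ge h-1.
\]
Hence $\|f\|_{r^-}\le\|f\|_{r^+}\le p^{1-h}\|f\|_R$, and \eqref{eq:U} applies.
\end{proof}

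\begin{proof}[Proof of Theorem \ref{thm:bound}]
Give $H$ the quotient norm. The norms take discrete sets of values, so $M'\to H$ has an isometric linear section. Pulling $M'_h$ back along it, we obtain a subspace of $H$, of codimension bounded as in Lemma \ref{lem:codim}, on which $U$ has norm at most $p^{2-h}$.

Let $p^{-h_1}\ge p^{-h_2}\ge\dotsb$ be the singular values of $U$ on $H$. Then $h_1\ge-1$, and at most $k\mu_E([0,h/k])+O(\chi)$ of the $h_i$ are less than $h-2$. The sum of the $j$ smallest slopes is at least $-\log_p\|\wedge^jU\|=h_1+\dots+h_j$. Thus, for $0\le s\le k$,
\[
\Phi_k(E,s)\le\sum_i\max(s-h_i,0)\le\int_0^{s+2}\bigl(k\mu_E([0,h/k])+O(\chi)\bigr)dh.
\]
The right-hand side is $k^2\Psi_E(s/k)+O(\chi k)$.
\end{proof}

\section{Slopes over modular curves}\label{sec:modular}

We now take $C=X_1(N)$ over $\Z_p$. Here $Z$ is the supersingular locus, $\nss=(p-1)\delta$ and $\chi=(p+1)\delta$. We extend scalars to $\C_p$ and use the linear version of $\varphi$, which carries the annulus at $z$ to the annulus at its Frobenius image $z'$. Then $U$ is the usual operator $U_p$, and \eqref{eq:U} still holds. Put $r=\frac1{p+1}$.

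Fix $0<\lambda<r$. For large $k$, choose a rational number $s=\lambda k+O(1)$ which is not a $U$-slope, and choose $t\in\C_p$ with $|t|=p^s$. Then
\begin{equation}\label{eq:generic-t}
|1-t\alpha|=\max(1,|t\alpha|)\ge1\quad\text{for every eigenvalue $\alpha$ of $U$.}
\end{equation}
The bulk of the section proves the next estimate. Constants may depend on $p$, $N$ and $\lambda$.

\begin{proposition}\label{prop:det}
We have $\log_p|\det(1-tU)|\ge\frac12\chi s^2-O(k^{3/2}\log k)$.
\end{proposition}

We first prove it for a perturbation of $U$ of small rank, and then remove the perturbation.

\subsection{The matrix of $U$}
Write $w=w_0+(p-1)u$ with $2\le w_0\le p$. For $i\ge1$, choose a $\Z_p$-complement $\mathcal B_i$ to $A\cdot M_{w_0+(i-1)(p-1)}$ in the module $M_{w_0+i(p-1)}$ of integral forms of level $\Gamma_1(N)$. It has rank $\nss$. Put $\mathcal B_0=M_{w_0}$. By \cite[\S2.6]{Katz}, for $0\le v<1$ the elements of $M(v)$ have unique expansions $f=\sum b_iA^{u-i}$ with $b_i\in\mathcal B_i\otimes\C_p$, and
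\begin{equation}\label{eq:katz}
\|f\|_v\asymp\max_i|b_i|p^{iv}.
\end{equation}
Let $M=M(r)$, with the norm $\|f\|=\max|b_i|p^{ir}$. Fix $\varpi$ of valuation $r$. As $b$ runs over bases of the $\mathcal B_i$, the forms $\varpi^ibA^{u-i}$ are an orthonormal basis of $M$. We call $i$ the \emph{degree} of such a basis vector.

Letting $v$ increase to $r$ in \eqref{eq:U}, we find that the matrix of $U$ is $DB$, where $D$ is the scalar $\varpi^{(p-1)i}$ in degree $i$ and the entries of $B$ are $O(1)$. This matrix defines a compact operator on $M$ with the usual Fredholm determinant, and
\begin{equation}\label{eq:hodge}
\log_p\|\wedge^jU\|\le-\frac{j^2}{2\chi}+O(j).
\end{equation}

Let $n=\lfloor s/((p-1)r)\rfloor$. Since $\lambda<r$, we have $n\le u$ for large $k$. Split the basis into degrees $\le n$ and degrees $>n$, and write $B_{11},B_{12},B_{21},B_{22}$ for the blocks of $B$. We show that $B_{11}$ is nearly invertible, using a normal form for $\varphi$.

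\begin{lemma}\label{lem:normal}
There is a $c>0$ with the following property. Let $x$ and $x'$ be the coordinates at $z$ and $z'$. The annulus $|v_p(x)-r|\le c$ has a coordinate $y$ with $|y|=p^r|x|$ and
\[
\varphi^*x'=\theta\,(y^p+y^{-1}),
\]
where $\theta$ is a constant of valuation $pr$.
\end{lemma}
\begin{proof}
By \cite{DR}, the completed local ring above $z$ of the curve of level $\Gamma_1(N)\cap\Gamma_0(p)$ is $W[[\xi_1,\xi_2]]/(\xi_1\xi_2-p)$. The canonical subgroup identifies the annulus $0<v_p(x)<pr$ with the annulus $0<v_p(\xi_1)<pr$, with $|x|=|\xi_1|$, and $\varphi$ becomes the second degeneracy map. Modulo $p$, that map is Frobenius on the branch $\xi_2=0$ and an isomorphism on the branch $\xi_1=0$. So
\[
\varphi^*x'=\sum_{i\ge0}\alpha_i\xi_1^i+\sum_{j\ge1}\beta_j\xi_2^j
\]
with coefficients in $W$, where $p\mid\alpha_i$ for $i<p$, and $\alpha_p$ and $\beta_1$ are units.

Put $\xi_1=\varpi_zy_0$, where $\varpi_z^{p+1}=p\beta_1/\alpha_p$, and put $\theta=\alpha_p\varpi_z^p$. Then $\varphi^*x'/\theta$ differs from $y_0^p+y_0^{-1}$ by at most $p^{-r}$ on $|y_0|=1$. The derivative of $y^p+y^{-1}$ is a unit on that circle. Hensel's lemma now gives $y$, with $|y/y_0-1|<1$, on a thin annulus around the circle.
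\end{proof}

\begin{lemma}\label{lem:transverse}
There is a constant $c_1$ such that all but $O(\log k)$ singular values of $B_{11}$ are at least $k^{-c_1}$.
\end{lemma}
\begin{proof}
Let $L=\lceil c_2\log k\rceil$, with $c_2$ to be chosen, and let $J=\lfloor(n-L)/(p+1)\rfloor$. Let $f$ lie in the span of the basis vectors of degree at most $n-3L$.

View $f$ as a section of $\omega^k\otimes\Omega^1$. Then $Uf$ is the trace under $\varphi$ of the differential $V^*f$, where $V^*$ acts on the factor $\omega^k$. Let $\eta'$ be an integral generator of $\omega$ at $z'$. On the annulus of Lemma \ref{lem:normal}, write
\[
V^*f=(\theta y^p)^{u+1}g(y)\,\varphi^*(\eta')^k\,\frac{dy}y,\qquad g(y)=\sum_{i\in\Z}g_iy^{-i}.
\]
There $V^*$ still multiplies norms on $\omega$ by $|x|$, so $|x|^{p(u+1)}|g|=|x|^{k+1}|f|$. As $k+1+\frac w{p-1}=pu+O(1)$, this gives $|g|\asymp|f|^*$. Comparing with \eqref{eq:katz} on the circles $v_p(x)=r\pm c$ yields
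\begin{equation}\label{eq:tails}
|g_i|\ll p^{-cL}\|f\|\qquad\text{if }i<-L\text{ or }i\ge(p+1)J.
\end{equation}

Near $z'$, expand $Uf=\sum_m\gamma_m(x')^{u-m}(\eta')^kdx'$. Traces preserve residues. Computing the residue on a circle $|y|>1$, we get
\begin{equation}\label{eq:binomial}
\theta^{-m}\gamma_m=\sum_ig_i\binom{m-u-1}{(pm-i)/(p+1)},
\end{equation}
where the sum is over those $i$ for which the lower entry is a non-negative integer.

Write $Uf=F_1+F_2$, with $F_1$ in degrees $\le n$ and $F_2$ in degrees $>n$. Then $\|F_1\|_{pr}\ll\|B_{11}f\|$ and $\|F_2\|_r\ll p^{-(p-1)rn}\|f\|$. Cauchy's estimates on these two circles give
\begin{equation}\label{eq:cauchy}
|\theta^{-m}\gamma_m|\ll\max\bigl(\|B_{11}f\|,\ p^{-(p-1)rL}\|f\|\bigr)\qquad(m\le n-L).
\end{equation}

Now require $g_i=0$ for $|i|\le L$, at every $z$. The forms $f$ that remain make up a subspace of codimension $O(L)$ in degrees $\le n$. Given such an $f$, choose $z$ so that $\|f\|_r$ is attained on the boundary circle at $z$. Then $\max|g_i|\asymp\|f\|$.

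For large $k$ we have $L\ge p^2$, so every $i$ with $L<i<(p+1)J$ can be written $i=pm_0+(p+1)b$ with $0\le m_0\le p$ and $0\le b<J$. For $m=m_0+(p+1)a$, the binomial coefficient in \eqref{eq:binomial} is
\[
\binom{(p+1)a-G}{pa-b},\qquad G=u+1-m_0\ge(p+1)J.
\]
We apply Lemma \ref{lem:binomial} for each $m_0$. It gives an $m$ with $0\le m<(p+1)J$ for which the terms with $L<i<(p+1)J$ in \eqref{eq:binomial} have a sum of size at least $k^{-c_3}\|f\|$. Here $c_3$ does not depend on $c_2$. If $c_2$ is large, then \eqref{eq:tails} makes the other terms smaller, and \eqref{eq:cauchy} gives $\|B_{11}f\|\gg k^{-c_3}\|f\|$.
\end{proof}

\begin{lemma}\label{lem:perturb}
There is an operator $U'$ on $M$ such that $U'-U$ has rank $O(\log k)$ and norm $O(1)$, and $\log_p|\det(1-tU')|\ge\frac12\chi s^2-O(k\log k)$.
\end{lemma}
\begin{proof}
Replace the singular values of $B_{11}$ that are less than $k^{-c_1}$ by $1$, and call the modified matrix $B'$. Then $\|(B_{11}')^{-1}\|\le k^{c_1}$. Let $L$ be an integer which is a large multiple of $\log k$. Obtain $D'$ from $D$ by changing the entries in degrees $n-L<i\le n$ to $1$, and those in degrees $n<i\le n+L$ to $0$. Set $U'=D'B'$.

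If $D_1'$ and $D_2'$ are the two blocks of $D'$, then
\[
\det(1-tU')=\det(tD_1')\cdot\det\begin{pmatrix}(tD_1')^{-1}-B_{11}'&-B_{12}\\-tD_2'B_{21}&1-tD_2'B_{22}\end{pmatrix}.
\]
The last matrix is within $O(p^{-(p-1)rL})$ of $\left(\begin{smallmatrix}-B_{11}'&-B_{12}\\0&1\end{smallmatrix}\right)$, whose inverse has norm $O(k^{c_1})$. So its determinant has absolute value $|\det B_{11}'|\ge k^{-O(k)}$. Finally,
\[
\log_p|\det(tD_1')|=\nss\sum_{i=1}^n\bigl(s-(p-1)ri\bigr)+O(k\log k)=\tfrac12\chi s^2+O(k\log k).\qedhere
\]
\end{proof}

\subsection{Removing the perturbation}
Even a perturbation of rank one can move every slope of an operator. This does not happen here, because of an archimedean bound on congruences between eigenforms. Let
\[
S=S_w(\Gamma_1(N)\cap\Gamma_0(p))\subset M.
\]
It has dimension $d_k=\chi k+O(1)$.

\begin{lemma}\label{lem:basis}
There is a $U$-stable subspace $S'\subset S$ of codimension $O(k^{1/2}\log k)$ on which $\log_p\|(1-tU)^{-1}\|\le O(k^{3/2})$.
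\end{lemma}
\begin{proof}
The norm $\|f\|_0$ is the supremum of the absolute values of the Fourier coefficients. For $f\in S$, the rational function $f^{p-1}/A^w$ has degree $O(k)$. So the logarithm of its size has slope $O(k)$ along each supersingular annulus, and
\[
\|f\|_0\le\|f\|_r\le p^{O(k)}\|f\|_0.
\]
We may therefore work with $\|\cdot\|_0$.

Take the basis of $S$ consisting of the forms $f(e\tau)$, with $f$ a normalized newform. It splits into blocks $\{f(e\tau),f(pe\tau)\}$ with $f$ of level prime to $p$, and $\{f(e\tau)\}$ with $f$ new at $p$, where $p\nmid e$ in both cases. Each block spans a $U$-stable subspace, on which $U$ has an integral matrix. For a union $I$ of blocks, let
\[
\iota(I)=-\log_p\Bigl\|\bigwedge_{f\in I}f\Bigr\|_0\ge0.
\]

A form in $S$ is determined by its first $O(k)$ Fourier coefficients. Among these columns, the coefficient matrix of the basis has a non-zero maximal minor $\Delta$. The entries are algebraic integers whose complex absolute values are $k^{O(k)}$, and Galois conjugation permutes the rows. Thus $\Delta^2$ is a non-zero rational integer of size $k^{O(k^2)}$. For the whole basis we conclude that $\iota\le v_p(\Delta)=O(k^2\log k)$.

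Start with $I$ equal to the whole basis. Suppose some combination satisfies
\[
\Bigl\|\sum_{f\in I}c_ff\Bigr\|_0<p^{-k^{3/2}}\max|c_f|.
\]
Deleting a block that contains a largest coefficient then lowers $\iota(I)$ by more than $k^{3/2}$. After $O(k^{1/2}\log k)$ deletions there is no such combination. Let $S'$ be the span of the remaining forms.

On $S'$, the norms $\|\cdot\|_0$ and $\max|c_f|$ agree up to a factor $p^{k^{3/2}}$. For the second of these, $(1-tU)^{-1}$ has norm at most $|t|$, by \eqref{eq:generic-t} and Cramer's rule on each block.
\end{proof}

\begin{lemma}\label{lem:quotient}
The operator $\bar U$ induced on $M/S$ satisfies $\log_p\|(1-t\bar U)^{-1}\|\le O(k)$.
\end{lemma}
\begin{proof}
The two slopes on an old block add up to $k+1$, and a new block has slope $k/2$. So $v_p(\det U|_S)=d_kk/2+O(k)$. We have $|\det U|_S|\cdot\|\wedge^j\bar U\|\le\|\wedge^{d_k+j}U\|$, and \eqref{eq:hodge} gives
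\[
\log_p\|\wedge^j\bar U\|\le-jk+O(k+j).
\]
As $s<k/2$, it follows that $\|\wedge^j(t\bar U)\|\le p^{O(k)}$ uniformly in $j$. The entries of the Fredholm resolvent $\det(1-t\bar U)(1-t\bar U)^{-1}$ are signed sums of minors of $t\bar U$ (see \cite{Serre}). Finally, $|\det(1-t\bar U)|\ge1$ by \eqref{eq:generic-t}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:det}]
Choose an orthogonal decomposition $M=M_1\oplus M_2\oplus M_3$ with $M_1=S'$ and $M_1\oplus M_2=S$. Then $1-tU$ is block upper triangular, say with diagonal blocks $T_1,T_2,T_3$.

Factor $U'-U=XY$ through $\C_p^{\rho}$, where $\rho=O(\log k)$ and $X,Y$ have norm $O(1)$. Then
\[
\det(1-tU')=\det\begin{pmatrix}1-tU&tX\\Y&1\end{pmatrix}=\det T_1\cdot\det T_3\cdot\det\Sigma.
\]
Here $\Sigma$ is the Schur complement on $M_2\oplus\C_p^\rho$ obtained by eliminating $M_1\oplus M_3$.

By Lemmas \ref{lem:basis} and \ref{lem:quotient}, every entry of $\Sigma$ has size at most $p^{O(k^{3/2})}$. By triangularity, the elimination leaves the diagonal block on $M_2$ unchanged. That block is $T_2$, with entries of size at most $p^{O(k)}$. Each term in the expansion of $\det\Sigma$ has at most $2\rho$ factors from outside this block, so
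\[
\log_p|\det\Sigma|\le O(k\dim M_2+\rho k^{3/2})=O(k^{3/2}\log k).
\]
By \eqref{eq:generic-t}, $|\det T_1\det T_3|\le|\det(1-tU)|$. Lemma \ref{lem:perturb} completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:modular}]
By \eqref{eq:generic-t}, $\log_p|\det(1-tU)|$ is the sum of $\max(s-s',0)$ over the $U$-slopes $s'$. Slopes below $k/2$ are classical \cite{Col} and old at $p$. By Eichler--Shimura--Deligne, they are the slopes of $L_k(E_N,T)$ below $k/2$, apart from $O(1)$ Eisenstein slopes. Proposition \ref{prop:det} and Theorem \ref{thm:bound} therefore give
\[
\Phi_k(E_N,\lambda k)/k^2\to\chi\lambda^2/2\qquad(0<\lambda<r).
\]
Give each normalized slope the mass $1/k$. Any weak limit of these measures equals $\chi\Leb$ on $[0,r)$ and, by symmetry, on $(1-r,1]$. That accounts for mass $2\chi r=2\delta$, which is the total mass. So the limit is $2\delta\mu_G$.
\end{proof}

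\section{Degenerations and the generic Newton polygon}\label{sec:generic}

We now prove Theorem \ref{thm:main}. Fix a prime $\ell\ne p$ and an isomorphism $\bar\Q_\ell\simeq\bar\Q_p$. For any of the families below, $\cF$ denotes $\Sym^k$ of the $\ell$-adic $H^1$ of the fibers, extended by zero across the singular fibers. Thus $L_k(E,T)$ is the reversed characteristic polynomial of Frobenius on $H^1(C_{\bar\F_p},\cF)$, and $H^0=H^2=0$.

Over $\cM_d$ the discriminant divisor is \'etale and $\cF$ is tame along it. So these cohomology groups form a lisse sheaf on $\cM_d$. This sheaf has a crystalline companion \cite{Ked}, to which the Grothendieck--Katz specialization theorem \cite[Theorem 2.3.1]{Katz2} applies. Hence the Newton polygon is constant on a dense open subset $\cU_k$, and at every point of $\cM_d$ it lies on or above this generic polygon. Write $\Phi_k^{\rm gen}$ for the Legendre transform of the generic polygon, so that
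\begin{equation}\label{eq:GK}
\Phi_k(E,s)\le\Phi_k^{\rm gen}(s)\qquad\text{for all }E\in\cM_d(\bar\F_p).
\end{equation}
Set $\mu=2d\,\mu_G+(10d-2)\Leb_{[0,1]}$ and $\Psi(\lambda)=\int\max(\lambda-x,0)\,d\mu(x)$. We bound $\Phi_k^{\rm gen}$ from both sides.

\begin{proposition}\label{prop:upper}
For $0\le\lambda\le1$, we have $\Phi_k^{\rm gen}(\lambda k)\le k^2\Psi(\lambda)+O(k)$.
\end{proposition}
\begin{proof}
In an affine coordinate, the differential of the classifying map vanishes to the same order as $\mathcal W=2a_4a_6'-3a_4'a_6$. Fix a point of $\PP^1$. The $2$-jets of $a_4$ and $a_6$ there can be prescribed freely, and on $\cM_d$ their values are not both zero. So the condition $\mathcal W=\mathcal W'=0$ at that point has codimension two in $\cM_d$. The same is true of the condition that $\mathcal W=0$ and the fiber is supersingular.

Now let the point vary. On a dense open subset of $\cM_d$, the classifying map has only ramification of index two, and none at supersingular points. Such an $E$ is tame, with $n_\infty=12d$ and $\nss=(p-1)d$. Thus $\mu_E=\mu$. Apply Theorem \ref{thm:bound} to a curve of this kind in $\cU_k$. The curve depends on $k$, but the implied constant does not.
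\end{proof}

For the other direction we use a semicontinuity result of Deligne \cite[\S1.10]{Del}, whose proof we recall.

\begin{lemma}\label{lem:deligne}
Let $\cH$ be a lisse $\bar\Q_\ell$-sheaf on a smooth affine curve $T$ over a finite field, and let $0$ be a point at infinity. Form $\Phi_\tau(s)$ from the slopes of Frobenius at a closed point $\tau$, and $\Phi_0(s)$ from the slopes of a Frobenius element of the decomposition group at $0$. Then $\sup_\tau\Phi_\tau(s)\ge\Phi_0(s)$.
\end{lemma}
\begin{proof}
The number $\Phi(s)$ is the maximum over $j$ of $js$ minus the least slope of the $j$-th exterior power. So it is enough to show that if all slopes at closed points are at least $c$, then so are all slopes at $0$.

After passing to a finite cover, the inertia group $I$ at $0$ acts unipotently. The monodromy filtration then shows that the least slope at $0$ occurs on $\cH^I$. The slopes of $H^0$ and $H^2_c$ are at least $c$, because these are a subspace and a negative Tate twist of a quotient of each stalk. The Euler product of $\cH$ has no reciprocal zero or pole of slope less than $c$, and $H^0_c=0$. So the slopes of $H^1_c$ are at least $c$. Finally, $\cH^I/H^0$ embeds in $H^1_c$.
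\end{proof}

\begin{proposition}\label{prop:lower}
For $0\le s\le k$, we have
\[
\Phi_k^{\rm gen}(s)\ge d\,\Phi_k(E_6,s)+(10d-2)\frac{s^2}2-O(k).
\]
\end{proposition}
\begin{proof}
The curve $X_1(6)$ is a projective line, with coordinate $b$ say. It has four cusps and $\delta=1$. We degenerate twice, enlarging the finite field when convenient. Each of the strings of slopes $0,\dots,k$ and $1,\dots,k+1$ contributes $s^2/2+O(k)$ to a Legendre transform.

\smallskip
\emph{Step 1.} Choose distinct ordinary points $b_1,\dots,b_{d-1}\ne\infty$ of $Y_1(6)$. For $\tau\ne0$, let $E'_\tau$ be the pullback of $E_6$ by the degree $d$ map
\[
b=t+\tau\sum_{i=1}^{d-1}\frac1{t-b_i}.
\]
The closure of the graphs is a proper flat family $\mathcal C\subset\PP^1\times X_1(6)\times\mathbf A^1$. Its fiber $\mathcal C_0$ consists of the diagonal and the lines $t=b_i$. These are $d$ copies of $X_1(6)$, meeting in $d-1$ nodes.

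Away from the nodes, $\mathcal C\to X_1(6)\times\mathbf A^1$ is \'etale along $\mathcal C_0$, so there are no vanishing cycles there. At the nodes $\cF$ is lisse. Normalization and the Picard--Lefschetz formula give exact sequences
\begin{gather*}
0\to\bigoplus_i\cF_{b_i}\to H^1(\mathcal C_0,\cF)\to H^1(X_1(6),\cF)^{\oplus d}\to0,\\
0\to H^1(\mathcal C_0,\cF)\to H^1(\mathcal C_{\rm gen},\cF)\to\bigoplus_i\cF_{b_i}(-1)\to0,
\end{gather*}
where $\mathcal C_{\rm gen}$ is the geometric generic fiber. Since $b_i$ is ordinary, $\cF_{b_i}$ has slopes $0,1,\dots,k$.

We apply Lemma \ref{lem:deligne} to the open set of $\tau\ne0$ for which the map is unramified above the cusps. It produces a curve $E'=E'_\tau$ over a finite field with
\[
\Phi_k(E',s)\ge d\,\Phi_k(E_6,s)+(2d-2)\frac{s^2}2-O(k).
\]
The curve $E'$ is semistable, has $\delta=d$, and has $4d$ singular fibers.

\smallskip
\emph{Step 2.} The Weierstrass coefficients of $E'$ are coprime forms of degrees $4d$ and $6d$. Join this pair by a line to a point of $\cM_d$. A dense open subset of the line lies in $\cM_d$.

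Vanishing cycles at $E'$ occur only at its singular fibers. Let $z$ be a zero of order $m$ of its discriminant. We may assume that the reduction at $z$ is split. Over the henselization of the two-dimensional base at $z$, the $\ell$-power torsion of the torus lifts. So $\cF$ has a filtration there whose graded pieces are the extensions by zero of $\Q_\ell(-i)$, for $0\le i\le k$.

The generic discriminant has $m$ distinct zeros specializing to $z$. The vanishing cycles of the extension by zero of $\Q_\ell$ are therefore $\Q_\ell^m/\Q_\ell$, in degree one, with a Galois action of finite order. Thus $z$ contributes $m-1$ strings $0,\dots,k$.

The sum of $m-1$ over all $z$ is $12d-4d=8d$. Since $H^2$ vanishes for $E'$, the nearby cohomology has the slopes of $L_k(E',T)$ together with these $8d$ strings. Lemma \ref{lem:deligne} and \eqref{eq:GK} now give
\[
\Phi_k^{\rm gen}(s)\ge\Phi_k(E',s)+8d\,\frac{s^2}2-O(k).\qedhere
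\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By Theorem \ref{thm:modular} with $N=6$,
\[
\Phi_k(E_6,\lambda k)/k^2\to2\int\max(\lambda-x,0)\,d\mu_G(x).
\]
Propositions \ref{prop:upper} and \ref{prop:lower} then give $\Phi_k^{\rm gen}(\lambda k)/k^2\to\Psi(\lambda)$ for $0\le\lambda\le1$.

Give each $s_i(k)/k$ the mass $1/k$. Any weak limit of these measures is supported on $[0,1]$, has total mass $12d-2$, and has the same integral as $\mu$ against every function $\max(\lambda-x,0)$. It therefore equals $\mu$. Dividing by $12d-2$ proves the theorem.
\end{proof}

\appendix
\section{A matrix of binomial coefficients}\label{app}

This appendix proves the estimate used in Lemma \ref{lem:transverse}.

\begin{lemma}\label{lem:binomial}
Let $J\ge1$ and $G\ge(p+1)J$ be integers. The matrix
\[
\left(\binom{(p+1)a-G}{pa-b}\right)_{0\le a,b<J}
\]
is invertible, and its inverse has $p$-adic norm at most $G^{O(1)}$. The implied constant depends only on $p$.
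\end{lemma}
\begin{proof}
By Legendre's formula, a product of $j$ consecutive non-zero integers of size $O(G)$ has valuation $j/(p-1)+O(\log G)$. Consider a quotient of boundedly many such products. Call it \emph{balanced} if its numerator and denominator have the same number of factors, up to $O(1)$. A balanced quotient has valuation $O(\log G)$.

Suppose that the matrix sends $(x_b)$ to a vector of norm at most $1$. We must show that $|x_b|\le G^{O(1)}$. We have
\[
\binom{(p+1)a-G}{pa-b}=\binom{(p+1)a-G}{pa}\phi_b(a),\qquad
\phi_b(X)=\prod_{l=1}^b\frac{pX-l+1}{X-G+l}.
\]
The binomial coefficient on the right has a negative upper entry, so it is balanced. Hence $R=\sum_bx_b\phi_b$ satisfies $|R(a)|\le G^{O(1)}$ for $0\le a<J$. This bounds $x_0=R(0)$.

Let $Q(X)=\prod_{l=1}^{J-1}(X-G+l)$. Then $QR$ is a polynomial of degree less than $J$. For $1\le l<J$, Lagrange interpolation gives
\[
\Res_{X=G-l}R=\sum_{a=0}^{J-1}R(a)\,\frac{Q(a)}{Q'(G-l)}\prod_{\substack{0\le a'<J\\a'\ne a}}\frac{G-l-a'}{a-a'}.
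\]
Since $G\ge2J$, no factor in the coefficient of $R(a)$ vanishes, and that coefficient is balanced. So the residues have size at most $G^{O(1)}$.

On the other hand, put $y_l=p(G-l)$. The definition of $\phi_b$ gives
\[
\Res_{X=G-l}R=\pm\frac{y_l(y_l-1)\dotsm(y_l-l+1)}{(l-1)!}\sum_{b=l}^{J-1}\binom{y_l-l}{b-l}x_b.
\]
The factor before the sum is balanced, because $y_l\ge l$. So each sum has size at most $G^{O(1)}$. These sums are obtained from $x_1,\dots,x_{J-1}$ by a unitriangular integer matrix, and the lemma follows.
\end{proof}

\end{document}
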